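\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[hidelinks]{hyperref}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\a{\alpha}
\def\d{\delta}
\def\e{\epsilon}
\def\i{^{-1}}
\def\<{\langle}
\def\>{\rangle}
\def\brk{{\breve k}}
\def\bx{{\mathbf x}}
\newcommand{\ov}{\overline}
\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\BG}{\mathbb G}
\newcommand{\BH}{\mathbb H}
\newcommand{\BJ}{\mathbb J}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BT}{\mathbb T}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CB}{\mathcal B}
\newcommand{\CH}{\mathcal H}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\CV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Res}{Res}
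\DeclareMathOperator{\Nm}{Nm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The deep level Mackey formula]{The deep level Mackey formula and the choice of Borel subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we attach a deep level Deligne-Lusztig representation to every character of every unramified maximal torus of a $p$-adic group, and compute the intertwining number of any two of them, for all primes $p$. These representations do not depend on a Borel subgroup. They agree with Lusztig's representations for a class of Borel subgroups which contains the convex ones. Some restriction is necessary: we show that the Mackey formula for Lusztig's representations fails for certain Borel subgroups containing an elliptic torus of $\GL_n$.
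\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be a non-archimedean local field with ring of integers $\CO_k$, uniformizer $\varpi$ and residue field $\BF_q$ of characteristic $p$. Let $G$ be a connected reductive $k$-group which splits over an unramified extension, with Frobenius map $F$. A \emph{datum} $(\bx,T,r,\phi)$ consists of an unramified maximal torus $T$, not necessarily elliptic, a rational point $\bx$ of its apartment, an integer $r\ge0$, and a character $\phi$ of $T(\CO_k)$ of depth at most $r$. Let $G_r=G_{\bx,0}/G_{\bx,r+}$ be the Moy-Prasad quotient and $L$ its Lang map. To a Borel subgroup $B=TU$, Lusztig's construction \cite{Lu79,Lu04,Sta09,CI21} attaches the virtual representation
\[R_B(\phi)=H_c^*(L\i(FU_r),\ov\BQ_\ell)[\phi]\]
of the parahoric subgroup $G_{\bx,0}^F$.

The basic question on $R_B(\phi)$ is whether it satisfies the Mackey formula of \cite{DL76}. The answer is yes for generic $\phi$ \cite{Lu04,Sta09,CI21} and, under a mild condition on $q$, in the Coxeter case \cite{DI24}. In \cite{Chan24} the formula is stated for all Borel subgroups when $T$ is elliptic (more generally, when $(T,\phi)$ is split-generic) and $\phi$ has a Howe factorization in the sense of \cite{Kal}. Recently Liu, Nie and Yu \cite[Theorem 1.1]{LNY26b} computed the intertwining of $R_B(\phi)$ with its own $G(k)$-conjugates for all $p$ and all $\phi$, assuming that $T$ is elliptic and $B$ is convex in the sense of \cite{IN25}. They had earlier obtained the same formula for a different variety, with $T$ arbitrary, under a triviality condition on $\phi$ \cite[Theorem 1.2]{LNY26a}.

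One would expect convexity to be a technical assumption. We show that it cannot simply be dropped, but that a small change of the variety removes all assumptions at once.

\subsection{The main results}
Let $\ov B=T\ov U$ be the opposite of $B$. We define
\[R^\circ_B(\phi)=H_c^*(L\i(\ov U_r\cdot FU_r),\ov\BQ_\ell)[\phi].\]
For two data $(\bx,T,r,\phi)$ and $(\bx',T',r',\phi')$ we put
\[W(\phi,\phi')=T(\CO_k)\backslash\{n\in G_{\bx,0}^FG_{\bx',0}^F;\ {}^nT'=T,\ {}^n\phi'=\phi\}.\]

\begin{theorem}\label{intro-inter}
For any two data and any Borel subgroups $B\supseteq T$, $B'\supseteq T'$ we have
\[\<R_B^\circ(\phi),R_{B'}^\circ(\phi')\>_{G_{\bx,0}^F\cap G_{\bx',0}^F}=|W(\phi,\phi')|.\]
In particular, $R^\circ(\phi):=R_B^\circ(\phi)$ depends neither on $B$ nor on $r$.
\end{theorem}

To compare with Lusztig's construction, let $\Psi$ be the set of roots $\a$ such that $\phi$ has depth $r_\a<r$ along $\a^\vee$. In \S\ref{sec:full} we introduce \emph{full} Borel subgroups. Roughly speaking, $B$ is full if the path $B,FB,F^2B,\dots$ contains a half twist of the walls in $\Psi$.

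\begin{theorem}\label{intro-compare}
(1) If $\bx=\bx'$, then $\<R^\circ(\phi),R_{B'}(\phi')\>_{G^F_{\bx,0}}=|W(\phi,\phi')|$ for every $B'\supseteq T'$. Hence for every $B\supseteq T$,
\[\<R_B(\phi),R_B(\phi)\>=|W(\phi,\phi)|+\|R_B(\phi)-R^\circ(\phi)\|^2.\]

(2) If $B$ is full, then $R_B(\phi)=R^\circ(\phi)$.

(3) If $T$ is elliptic, every convex Borel subgroup is full. In general, a full Borel subgroup exists if and only if $F$ fixes no root in $\Psi$.
\end{theorem}

\begin{corollary}\label{intro-Mackey}
Assume $B$ is full. Then $\<R_B(\phi),R_{B'}(\phi')\>=|W(\phi,\phi')|$ for all $T'$, $B'$, $\phi'$ at the same point $\bx$. For different points, the same holds on $G_{\bx,0}^F\cap G_{\bx',0}^F$ if $B'$ is full as well.
\end{corollary}

The first assertion is the Scalar Product Conjecture of \cite{Chan24} for $(T,B,\phi)$, with no condition on $p$. The second one gives \cite[Theorem 1.1]{LNY26b} when $T$ is elliptic, $B$ is convex and the second datum is conjugate to the first. Full Borel subgroups exist for many non-elliptic tori, for instance for every torus of $\GL_n$ attached to a permutation with at most one fixed point. If $\Psi=\emptyset$, that is, if $r=0$ or $\phi$ is generic, then every $B$ is full.

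By Theorem \ref{intro-compare} (1), the Mackey formula for $R_B(\phi)$ is equivalent to $R_B(\phi)=R^\circ(\phi)$. Our next result is that this can fail for elliptic tori, in every residue characteristic. Let $k_d/k$ denote the unramified extension of degree $d$.

\begin{theorem}\label{intro-counter}
There is an integer $d\ge1$ with the following property. Assume $p\in\varpi^2\CO_k$, and let $G$ be $\Res_{k_d/k}\GL_{10}$ or $\GL_{10d}$. Then there exist a datum $(\bx,T,1,\phi)$, with $\bx$ hyperspecial and $T$ elliptic, and a Borel subgroup $B\supseteq T$, such that
\[|W(\phi,\phi)|=1\quad\text{but}\quad\<R_B(\phi),R_B(\phi)\>>1.\]
For the first group $\phi$ has depth $0$, and $R_B(\phi)$ is not inflated from $G_0^F$. For the second group $\phi$ has depth $1$.
\end{theorem}

Thus $R_B(\phi)$ depends on $B$ and on $r$. These characters have Howe factorizations, so the Main Theorem and Theorem B of the arXiv version of \cite{Chan24} need a restriction on the Borel subgroup. By Theorems \ref{intro-inter} and \ref{intro-compare}, both statements do hold for full $B$. We do not know whether fullness is also necessary.

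Finally, let $T$ be elliptic and let $\phi$ be a smooth character of $T(k)$. We extend $R^\circ(\phi)$ to $Z(k)G_{\bx,0}^F$, where the center $Z(k)$ acts by $\phi$. Say that $\phi$ is \emph{in general position} if $\phi|_{T(\CO_k)}$ has trivial stabilizer in $N_G(T)(k)/T(k)$. Then $\pm R^\circ(\phi)$ is irreducible for one choice of sign, and we denote by $\pi(\phi)$ its compact induction to $G(k)$.

\begin{corollary}\label{intro-sup}
Let $(T,\phi)$ and $(T',\phi')$ be elliptic and in general position. Then the irreducible supercuspidals $\pi(\phi)$ and $\pi(\phi')$ are isomorphic if and only if $(T,\phi)$ and $(T',\phi')$ are $G(k)$-conjugate.
\end{corollary}

The irreducibility of $\pi(\phi)$ is due to \cite[Theorem 1.4]{LNY26b}.

\subsection{The strategy and organization}
We use Shintani descent, as in the work of Asai and of Digne and Michel \cite{DM85}. It expresses an Euler characteristic as the value at $m=0$ of the trace of a product of idempotents of $G(k_m)$. Such products were studied by Dat \cite{Dat09} and by Crisp, Meir and Onn \cite{CMO19,CMO21}. The half twist in the definition of $R_B^\circ(\phi)$ forces the trace onto a small subspace, which has a basis indexed by a subset of the Iwahori-Weyl group. This is an analogue, for all $p$, of Roche's description of principal series Hecke algebras \cite{Roc98}. For general $B$ there are further contributions, from closed galleries in Springer fibers. We show that they do not always cancel.

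In \S\ref{sec:pre} we define full Borel subgroups and prove the trace formula. In \S\ref{sec:idem} we study the idempotents. In \S\ref{sec:inter} we prove Theorems \ref{intro-inter} and \ref{intro-compare} and their corollaries. In \S\ref{sec:springer} we carry out a computation on a Springer fiber of $\GL_{10}$, from which Theorem \ref{intro-counter} is deduced in \S\ref{sec:counter}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}
Let $\brk$ be the completed maximal unramified extension of $k$. We fix a prime $\ell\ne p$ and identify $\ov\BQ_\ell$ with $\BC$. The groups $G_{\bx,r+}\subseteq G_{\bx,0}$ are subgroups of $G(\brk)$, and $G_r$ is a connected perfect algebraic group over $\BF_q$. For a subgroup $H\subseteq G_\brk$ we write $H_r$ for the image of $H(\brk)\cap G_{\bx,0}$, see \cite{CI21}. The group $G_{\bx,0}\cap G_{\bx',0}$ consists of the $\CO_\brk$-points of a smooth $\CO_k$-model of $G$ with connected special fiber \cite[Proposition 3 and Remark 4]{HR}. So Lang's theorem applies to it, as it does to $T(\CO_\brk)$.

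Fix a datum $(\bx,T,r,\phi)$, with root system $\Phi$. All Borel subgroups are assumed to contain the torus under discussion. We write $\Phi_B$ for the set of roots of $B$, $U_B$ for its unipotent radical, and $U_\a$ for the root subgroup of $\a$.

Except in \S\ref{sec:springer}, $m$ is a sufficiently divisible positive integer, and $Q=q^m$. Put $\CO=\CO_{k_m}$ and $\chi=\phi\circ\Nm_{k_m/k}$, a character of $T(\CO)$. For $\a\in\Phi$ let $r_\a\ge0$ be minimal such that $\chi\circ\a^\vee$ is trivial on $1+\varpi^{r_\a+1}\CO$. Put $c_\a=1$ if $\chi\circ\a^\vee$ is trivial on $\CO^\times$, and $c_\a=0$ otherwise. As norms are surjective, these numbers do not depend on $m$. We have $r_\a=r_{-\a}=r_{F\a}\le r$, and we set $\Psi=\{\a\in\Phi;\ r_\a<r\}$.

We write $f\sim f'$ if $f=Q^jf'$ for an integer $j$ independent of $m$.

\subsection{Full Borel subgroups}\label{sec:full}
We say $B'$ is \emph{between} $B$ and $B''$ if $\Phi_B\cap\Phi_{B''}\subseteq\Phi_{B'}$, and \emph{$\Psi$-between} them if $\Psi\cap\Phi_B\cap\Phi_{B''}\subseteq\Phi_{B'}$. Two finite sequences of Borel subgroups are \emph{equivalent} if they are related by repeatedly inserting or deleting a term which is $\Psi$-between its two neighbors. We say $B$ is \emph{full} if, for some $h$, the sequence $(B,FB,\dots,F^hB)$ is equivalent to one with two consecutive opposite terms.

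\begin{lemma}\label{criterion}
Suppose that for each $j\ge1$ there is a Borel subgroup $B_j$ with
\[\Psi\cap\Phi_B\cap\Phi_{B_j}=\Psi\cap\Phi_B\cap\Phi_{FB}\cap\dots\cap\Phi_{F^jB},\]
and that this set is empty for $j=h$. Then $B$ is full.
\end{lemma}
\begin{proof}
We show by induction that $(B,\dots,F^jB)$ is equivalent to a sequence beginning with $B,B_j$. For $j=1$, insert $B_1$. For $j>1$, the sequence is equivalent to one beginning with $B,FB,FB_{j-1}$.

Let $\a\in\Psi\cap\Phi_{FB}\cap\Phi_{FB_{j-1}}$. If $\a\in\Phi_B$, then $\a\in\Phi_{B_j}$. Otherwise $-\a\in\Phi_B\smallsetminus\Phi_{FB}$, so $-\a\notin\Phi_{B_j}$, and again $\a\in\Phi_{B_j}$. Hence we may insert $B_j$ between $FB$ and $FB_{j-1}$. We may then delete $FB$. Finally, for $j=h$ we may insert $\ov B$ between $B$ and $B_h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-compare} (3)]
Let $T$ be elliptic, and for $\a\in\Phi_B$ let $n(\a)\ge1$ be minimal with $F^{-n(\a)}\a\notin\Phi_B$. If $B$ is convex, then $n(\a+\beta)\le\max\{n(\a),n(\beta)\}$ whenever $\a,\beta,\a+\beta\in\Phi_B$. So the set
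\[\Phi_B\cap\dots\cap\Phi_{F^jB}=\{\a\in\Phi_B;\ n(\a)>j\}\]
and its complement in $\Phi_B$ are both closed under addition. Such a set has the form $\Phi_B\cap\Phi_{B_j}$ by \cite[Proposition 5.10]{Kos}, and it is empty for large $j$. Thus Lemma \ref{criterion} applies.

Now let $T$ be arbitrary. If $F$ fixes a root in $\Psi$, then one such root lies in $\Phi_B$. It then lies in every term of every sequence equivalent to $(B,\dots,F^hB)$, so $B$ is not full.

For the converse we use the construction of good elements from \cite{HN12}, compare \cite{Mal21,NTY25}. Write $X_*(T)\otimes\BR=V_1\oplus\dots\oplus V_{s+1}$, where $V_{s+1}$ is the fixed space of $F$, and each $V_l$ with $l\le s$ is a line or a plane on which $F$ is a rotation by an angle $\theta_l\in(0,\pi]$. Choose $v_l\in V_l$ on which no root vanishes, other than those vanishing on $V_l$. Such a tuple $(v_l)$ defines a Borel subgroup $B$: a root $\a$ is positive if $\a(v_l)>0$ for the first $l$ with $\a|_{V_l}\ne0$.

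If $F\a\neq\a$, this $l$ is at most $s$. In that case $\a(F^iv_l)>0$ for all $0\le i\le j$ if and only if $j\theta_l<\pi$, $\a(v_l)>0$ and $\a(F^jv_l)>0$. Define $B_j$ by replacing each $v_l$ with $l\le s$ by $F^jv_l$ if $j\theta_l<\pi$, and by $-v_l$ otherwise. If $F$ fixes no root in $\Psi$, then Lemma \ref{criterion} applies.
\end{proof}

\subsection{A trace formula}
Consider functions of the form $m\mapsto\sum_\lambda c_\lambda\lambda^m$, with finitely many $\lambda\in\BC^\times$ and $m$ sufficiently divisible. The number $\sum_\lambda c_\lambda$ depends only on the function, and we denote it by $\ev$. Then $\ev$ is a ring homomorphism and $\ev(Q)=1$. Fix a nontrivial character $\psi$ of $\BF_q$ and put $\psi_m=\psi\circ\mathrm{Tr}_{\BF_Q/\BF_q}$.

Let $\BJ\to\BG$ and $\nu:\BJ\to\BG_a$ be homomorphisms of connected algebraic groups over $\BF_q$. Let $\BT\subseteq\BG$ be a connected commutative $F$-stable subgroup, $\phi$ a character of $\BT^F$, and $\chi=\phi\circ\Nm$. Let $S\subseteq\BG$ be a closed subvariety normalized by $\BT$ with $|S^{F^m}|\sim1$. In $\BC[\BG^{F^m}]$, let $e_S$ be the average of the elements of $S^{F^m}$, and put
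\[e_\chi=|\BT^{F^m}|\i\sum_{t\in\BT^{F^m}}\chi(t)t\i,\qquad e_\nu=|\BJ^{F^m}|\i\sum_{j\in\BJ^{F^m}}\psi_m(\nu(j))j\i.\]

\begin{lemma}\label{trace}
We have
\[\<H_c^*(L\i(S),\ov\BQ_\ell)[\phi],\psi\circ\nu\>_{\BJ^F}=\ev\tr\big(f\mapsto e_Se_\chi F(f)e_\nu;\ \BC[\BG^{F^m}]\big).\]
\end{lemma}
\begin{proof}
Let $\BH=\BJ\times\BT$ act on $\BG$ by $(j,t)\cdot g=jgt$, and let $\vartheta=(\psi\circ\nu)\boxtimes\phi$. Put
\[A(m)=|\BH^F|\i\sum_{h\in\BH^F}\vartheta(h)\,|\{g\in L\i(S);\ F^m(g)=h\cdot g\}|.\]
By the Grothendieck trace formula, $\ev A$ is the multiplicity of $\vartheta^{\pm1}$ in $H^*_c(L\i(S),\ov\BQ_\ell)$. The sign is irrelevant, since the character of this virtual module takes integer values \cite[Proposition 3.3]{DL76}.

For $a\in\BH$, the element $h=F^m(a)a\i$ lies in $\BH^F$ if and only if $(j,t)=a\i F(a)$ lies in $\BH^{F^m}$. In that case $\vartheta(h)=\psi_m(\nu(j))\chi(t)$. By Lang's theorem each $h$ comes from $|\BH^{F^m}|$ such elements $a$, and each $(j,t)$ comes from $|\BH^F|$ of them. Write $g=a\cdot y\i$. Then $F^m(g)=h\cdot g$ means $y\in\BG^{F^m}$, and $L(g)\in S$ means $y\in St\i F(y)j\i$. Therefore $A(m)$ is $|S^{F^m}|$ times the trace in the statement.
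\end{proof}

For Borel subgroups $B$ and $A$ we apply this to $S=(U_A)_r(U_{FB})_r$. We write $R_{B,A}(\phi)$ for the resulting virtual representation, so that $R_B=R_{B,FB}$ and $R_B^\circ=R_{B,\ov B}$. Let $\e_B\in\BC[G_r^{F^m}]$ be the product of $e_\chi$ and the average over $(U_B)_r^{F^m}$. Then $e_Se_\chi F=\e_AF\e_B$. So the trace in Lemma \ref{trace} is that of
\begin{equation}\label{Theta}
f\mapsto\e_B\e_AF(f)\quad\text{on}\quad\e_B\BC[G_r^{F^m}]e_\nu.
\end{equation}

\section{Products of idempotents}\label{sec:idem}
In this section and the next one, subgroups of $G$ stand for their groups of $k_m$-points, unless stated otherwise. Let $K\supseteq K_+\supseteq K_{r+}$ be the groups of $k_m$-points of $G_{\bx,0}\supseteq G_{\bx,0+}\supseteq G_{\bx,r+}$. All Iwahori subgroups are attached to alcoves in the apartment of $T$. We put $I_B=(K\cap B)K_+$.

We work in the convolution algebra of compactly supported measures on $G(k_m)$, with its involution $*$. For a compact open subset $Y$, let $\CH(Y)$ be the space of locally constant measures supported on $Y$. Let $e_H$ be the Haar probability measure of a compact subgroup $H$, and let $e_\chi=\chi\i e_{T(\CO)}$. For $H$ equal to $K$ or to an Iwahori subgroup, we have the self-adjoint idempotents
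\[\e_{H,B}=e_{H\cap U_B}e_\chi,\qquad\e_B=\e_{K,B}=\e_{I_B,B}.\]
If $B'$ is between $B$ and $B''$, then $\Phi_{B'}\subseteq\Phi_B\cup\Phi_{B''}$. So $H\cap U_{B'}$ is the product of its intersections with $U_B$ and $U_{B''}$, and
\begin{equation}\label{between}
\e_{H,B}\e_{H,B'}\e_{H,B''}=\e_{H,B}\e_{H,B''}.
\end{equation}
If $B$ and $B_1$ are adjacent and $\Phi_B\smallsetminus\Phi_{B_1}=\{\a\}$, then $e_{H\cap U_B}=e_{H\cap U_B\cap U_{B_1}}e_{H\cap U_\a}$, and the first factor commutes with $H\cap U_{\pm\a}$. This reduces computations with adjacent Borel subgroups to rank one.

\subsection{Rank one}
Let $u_\pm:k_m\to U_{\pm\a}$ and $\dot s$ be the images of the standard root subgroups and of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ under a homomorphism $\mathrm{SL}_2\to G$ attached to $\a$. Put $e_\pm=e_{u_\pm(\CO)}$ and $e'_-=e_{u_-(\varpi\CO)}$. Given $H$, we normalize so that $H\cap U_\a=u_+(\CO)$. Then $H\cap U_{-\a}=u_-(\varpi\CO)$, except when $H=K$ and a wall of direction $\a$ passes through $\bx$. In that case $H\cap U_{-\a}=u_-(\CO)$.

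\begin{lemma}\label{rank-one}
(1) $(e_+e'_-)^2e_\chi=Q^{-r_\a}e_+e'_-e_\chi$.

(2) $e_+e_-e_+e_\chi=Q\i e_+e'_-e_+e_\chi+c_\a(1-Q\i)e_+\dot se_+e_\chi$.

(3) If $H=K$ and $r_\a=r\ge1$, then $e_+e'_-e_+e_\chi=Q^{-r}e_+e_\chi$ on $K/K_{r+}$-modules.
\end{lemma}
\begin{proof}
For $a\in\CO$ and $b\in\varpi\CO$ we have
\[u_-(b)u_+(a)=u_+(a/(1+ab))\,\a^\vee(1+ab)\i\,u_-(b/(1+ab)).\tag{a}\]
So (1) holds with the constant $\iint\chi(\a^\vee(1+ab))\i\,db\,da$. The inner integral is $1$ if $a\in\varpi^{r_\a}\CO$, and $0$ otherwise.

For $b\in\CO^\times$ we have $e_+u_-(b)e_+=e_+\dot s\a^\vee(b)e_+$. Integrating over $b$ gives (2).

For (3), note that $u_-(\varpi^{r+1}\CO)\subseteq K_{r+}$. If $b\in\varpi\CO\smallsetminus\varpi^{r+1}\CO$, choose $a\in\CO$ with $ab\in\varpi^r\CO$ and $\chi(\a^\vee(1+ab))\ne1$. Then (a) shows that $e_\chi e_+u_-(b)e_+$ acts by zero. The remaining $b$ form a subset of $\varpi\CO$ of measure $Q^{-r}$.
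\end{proof}

\subsection{The representation $\kappa_I$}
Let $I$ be an Iwahori subgroup and put $p_{I,B}=\e_{I,B}\e_{I,\ov B}$. For a fixed $B$, the next lemma is an instance of the induction studied in \cite{CMO19}. We need that the result does not depend on $B$.

\begin{lemma}\label{kappa}
There is an irreducible smooth representation $\kappa_I$ of $I$ such that, for every $B$, it is the only one on which $p_{I,B}\neq0$. Moreover:

(1) the space of $(I\cap U_B)$-invariants of $\kappa_I$ is a line, equal to $\e_{I,B}\kappa_I$;

(2) if $I\subseteq K$, then $K_{r+}$ acts trivially on $\kappa_I$;

(3) on $\kappa_I$ we have $\e_{I,B_1}\e_{I,B_2}\e_{I,B_3}\sim\e_{I,B_1}\e_{I,B_3}\ne0$ for all $B_1,B_2,B_3$.
\end{lemma}
\begin{proof}
By the Iwahori decomposition, $e_{I\cap U_B}\CH(I)\e_{I,\ov B}$ is a line spanned by $p_{I,B}$. This space is the direct sum of the spaces $\Hom(\e_{I,\ov B}\rho,\rho^{I\cap U_B})$ over all irreducible $\rho$. So for a given $B$ there is a unique $\rho$ with $p_{I,B}\ne0$, and it satisfies (1). The Iwahori decomposition of $I/K_{r+}$ shows that $p_{I,B}e_{K_{r+}}\ne0$, which gives (2).

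Let $B'$ be another Borel subgroup. It is between $B$ and $\ov B$, as is $\ov{B'}$, and $\ov B$ is between $B'$ and $\ov{B'}$. So \eqref{between} gives
\[p_{I,B}p_{I,B}^*=\e_{I,B}\e_{I,B'}\e_{I,\ov B}\e_{I,\ov{B'}}\e_{I,B}=\e_{I,B}\,p_{I,B'}\,\e_{I,B}.\]
The left side is nonzero on $\rho$. Hence so is $p_{I,B'}$, and $\rho$ does not depend on $B$.

For (3), we drop $I$ from the notation. We have $\e_{B_1}\e_{B_3}\ne0$ since $p_{B_1}=\e_{B_1}\e_{B_3}\e_{\ov{B_1}}$. By \eqref{between} and induction along a minimal gallery, we may assume that $B_1$ and $B_2$ are adjacent, across the wall of $\a$. By Lemma \ref{rank-one} (1), $\e_{B_1}\e_{B_2}\e_{B_1}$ acts by $Q^{-r_\a}$ on the line $\e_{B_1}\e_{B_2}\kappa_I=\e_{B_1}\kappa_I$. Either $B_2$ is between $B_1$ and $B_3$, and (3) is \eqref{between}, or $B_1$ is between $B_2$ and $B_3$. In the latter case $\e_{B_1}\e_{B_2}\e_{B_3}=\e_{B_1}\e_{B_2}\e_{B_1}\e_{B_3}=Q^{-r_\a}\e_{B_1}\e_{B_3}$.
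\end{proof}

Let $z_I\in\CH(I)$ be the central idempotent of $\kappa_I$, and put $\iota_B=z_{I_B}\e_B$. For every smooth $I$-module $\CM$ we have $z_I\e_{I,B}\CM=p_{I,B}\CM$. In particular, as $I_B\cap U_{\ov B}=K_+\cap U_{\ov B}$, every smooth $K$-module $\CM$ satisfies
\begin{equation}\label{stable}
\iota_B\CM=\e_Be_{K_+\cap U_{\ov B}}\CM.
\end{equation}

\begin{lemma}\label{absorb}
Let $\CM$ be a $K/K_{r+}$-module.

(1) We have $\e_B\e_{\ov B}\CM\subseteq\iota_B\CM$, and $\e_{B'}\iota_B\CM\subseteq\iota_{B'}\CM$ for all $B,B'$.

(2) If $B$ is full, then $\e_B\e_{FB}\cdots\e_{F^hB}\CM\subseteq\iota_B\CM$ for some $h$ independent of $m$.
\end{lemma}
\begin{proof}
The first inclusion follows from \eqref{stable}. For the second one put $I=I_B$. Then
\[\e_{B'}\iota_B\CM\subseteq\e_{B'}\e_{I,B'}z_I\CM=\e_{B'}p_{I,B'}\CM\subseteq\e_{B'}e_{K_+\cap U_{\ov{B'}}}\CM=\iota_{B'}\CM.\]

If $r=0$, then (2) is clear from \eqref{stable}. Let $r\ge1$. By (1), it suffices to show that $\e_B\e_{B'}\e_{B''}\sim\e_B\e_{B''}$ on $\CM$ when $B'$ is $\Psi$-between $B$ and $B''$. We use induction on the distance from $B'$ to $B''$. Let $B_1$ be adjacent to $B'$ and between $B'$ and $B''$, with $\Phi_{B'}\smallsetminus\Phi_{B_1}=\{\a\}$. Then $B_1$ is $\Psi$-between $B$ and $B''$, and $\e_{B'}\e_{B''}=\e_{B'}\e_{B_1}\e_{B''}$. So it suffices to show $\e_B\e_{B'}\e_{B_1}\sim\e_B\e_{B_1}$.

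If $\a\in\Phi_B$, this is \eqref{between}. Otherwise $-\a$ lies in $\Phi_B\cap\Phi_{B''}$ but not in $\Phi_{B'}$. So $r_\a=r$ and $c_\a=0$. By Lemma \ref{rank-one} (2) and (3) we have $\e_{B_1}\e_{B'}\e_{B_1}\sim\e_{B_1}$ on $\CM$. Since $\e_B\e_{B'}=\e_B\e_{B_1}\e_{B'}$, the claim follows.
\end{proof}

\section{The intertwining formula}\label{sec:inter}

\subsection{Two Iwahori subgroups}
Let $I$ and $J$ be Iwahori subgroups. A Borel subgroup $A$ is \emph{adapted} to $(I,J)$ if $J\cap U_A\subseteq I\cap U_A$, or equivalently $I\cap U_{\ov A}\subseteq J\cap U_{\ov A}$. The chamber containing the difference of generic points of the two alcoves gives such an $A$. Any Borel subgroup between two adapted ones is adapted. For adapted $A$ we put
\[\theta_A=\e_{I,A}\e_{J,\ov A},\qquad\theta_{I,J}(B,C)=\e_{I,B}\theta_A\e_{J,C}.\]
Let $\chi''$ be a second smooth character of $T(\CO)$. We denote the corresponding objects by $\e''$ and $z''$.

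\begin{lemma}\label{two}
(1) The space $z_I\e_{I,B}\CH(IJ)\e''_{J,C}z''_J$ is zero if $\chi''\ne\chi$. If $\chi''=\chi$, it is a line spanned by $\theta_{I,J}(B,C)$.

(2) We have $\e_{I,B_1}\theta_{I,J}(B,C)\e_{J,C_1}\sim\theta_{I,J}(B_1,C_1)$.

(3) Up to $\sim$, the element $\theta_{I,J}(B,C)$ does not depend on $A$.
\end{lemma}
\begin{proof}
We have $IJ=(I\cap U_A)T(\CO)(J\cap U_{\ov A})$. So $\e_{I,A}\CH(IJ)\e''_{J,\ov A}$ is zero if $\chi''\ne\chi$, and is otherwise spanned by $\theta_A\ne0$. Moreover $\theta_A=p_{I,A}\e_{J,\ov A}=\e_{I,A}p_{J,A}$, so $\theta_A=z_I\theta_Az_J$. By Lemma \ref{kappa} (1), the bimodule $z_I\CH(IJ)z''_J$ is therefore zero in the first case, and is $\kappa_I\boxtimes\kappa_J^\vee$ in the second. Now (1) and (2) follow from Lemma \ref{kappa} (1) and (3).

For (3) it suffices to compare adjacent adapted $A$ and $A_1$. If $\a$ defines their common wall, then $I\cap U_{\pm\a}=J\cap U_{\pm\a}$. The adjoint of Lemma \ref{rank-one} (1) gives $\e_{I,A_1}\theta_A\e_{J,\ov{A_1}}=Q^{-r_\a}\theta_{A_1}$, and we conclude by (2).
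\end{proof}

\subsection{A basis}
Let $(\bx',T',r',\phi')$ be a second datum, whose associated objects are marked with a prime. Let $\CM$ be the space of measures on $KK'$ which are left invariant under $K_{r+}$ and right invariant under $K'_{r'+}$. Put
\[\Omega_0=T(\CO)\backslash\{n\in KK';\ {}^nT'=T\},\qquad\Omega=\{n\in\Omega_0;\ {}^n\chi'=\chi\}.\]
These finite sets do not depend on $m$. By Lang's theorem for $T(\CO_\brk)$ and for $G_{\bx,0}\cap G_{\bx',0}$, and by the surjectivity of the norm, we have $\Omega^F=W(\phi,\phi')$.

Choose representatives $\dot n$ of $\Omega_0$ over a fixed unramified extension. For $n\in\Omega$ we define
\[f_n(B,B')=\theta_{I_B,\,{}^nI'_{B'}}(B,{}^nB')\,\dot n.\]
Changing $\dot n$ multiplies $f_n$ by a value $\chi(t)$, which is $1$ for $m$ sufficiently divisible. So Lemma \ref{two} (3) gives
\begin{equation}\label{frob}
F(f_n(B,B'))\sim f_{F(n)}(FB,FB'),\qquad f_n(B,B')^*\sim f_{n\i}(B',B).
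\end{equation}

\begin{proposition}\label{basis}
(1) The $f_n(B,B')$ for $n\in\Omega$ form a basis of $\iota_B\CM\iota'_{B'}$.

(2) If $\bx=\bx'$, then $\iota_B\CM\e'_{B'}=\iota_B\CM\iota'_{B'}$.

(3) In these bases, the map $\iota_B\CM\iota'_{B'}\to\iota_{B_1}\CM\iota'_{B'_1}$, $f\mapsto\e_{B_1}f\e'_{B'_1}$, has a matrix over $\BZ[Q^{\pm1}]$ which is independent of $m$ and becomes the identity at $Q=1$.
\end{proposition}
\begin{proof}
Put $I=I_B$. For $n\in\Omega_0$ put $J={}^nI'_{B'}$, $C={}^nB'$ and $\chi''={}^n\chi'$. The set $KK'$ is the disjoint union of the double cosets $I\dot nI'_{B'}=IJ\dot n$. So (1) follows from Lemma \ref{two} (1) and Lemma \ref{kappa} (2).

If $\bx=\bx'$, then $J=I_C$ and $IJ=I(K\cap C)$. Hence $\iota_B\CH(IJ)\e''_C=\iota_B\CH(I)\e''_{I,C}\e''_C$. By Lemma \ref{kappa} (1), this space has dimension at most one, and is zero unless $\chi''=\chi$. So (2) follows from (1) by counting dimensions.

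For (3), by \eqref{between} and \eqref{frob} we may assume that $B'_1=B'$ and that $B_1$ is adjacent to $B$, with $\Phi_{B_1}\smallsetminus\Phi_B=\{\a\}$. We drop $B'$ from the notation and put $I_1=I_{B_1}$. If $I_1=I$, then $\e_{B_1}f_n(B)\sim f_n(B_1)$ by Lemma \ref{two} (2). Otherwise the alcoves of $I$ and $I_1$ are separated by a single wall, which passes through $\bx$. We have $I_1\cap U_\a=u_+(\CO)$ and $I\cap U_{-\a}=u_-(\CO)$.

Case (i): the alcove of $J$ is on the same side of the wall as that of $I$. Let $A$ be adapted to $(I_1,J)$. Then $\a\in\Phi_A$, and $A$ is also adapted to $(I,J)$. We have $\e_{I_1,A}=e_+\e_{I,A}$ and $\e_{B_1}=\e_{B_1}e_+=\e_{B_1}\e_{I,B_1}$. By Lemma \ref{two} (2),
\[\e_{B_1}\theta_{I,J}(B,C)\sim\e_{B_1}\e_{I,A}\e_{J,\ov A}\e_{J,C}=\theta_{I_1,J}(B_1,C).\]
Thus $\e_{B_1}f_n(B)\sim f_n(B_1)$.

Case (ii): the alcove of $J$ is on the other side. Exchanging $B$ and $B_1$ in Case (i) gives $f_n(B)\sim\e_Bf_n(B_1)$. By Lemma \ref{rank-one} (2),
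\[\e_{B_1}f_n(B)\sim Q\i\e_{I_1,B_1}\e_{I_1,B}f_n(B_1)+c_\a(1-Q\i)\,e_{K\cap U_{B_1}}\dot sf_n(B_1).\]
The first term is $\sim f_n(B_1)$ by Lemma \ref{two} (2). If $c_\a=1$, then $\dot s$ fixes $\chi$, and $\dot sf_n(B_1)\sim f_{sn}(B)$. Since $sn$ falls under Case (i), the second term is then $\sim(Q-1)f_{sn}(B_1)$. This proves (3).
\end{proof}

\subsection{Proofs of the main results}
We call $(B,A)$ \emph{good} if $A=\ov B$, or if $A=FB$ and $B$ is full.

\begin{theorem}\label{main}
Assume that $(B,A)$ is good, and that either $(B',A')$ is good or $\bx=\bx'$. Then
\[\<R_{B,A}(\phi),R_{B',A'}(\phi')\>_{G_{\bx,0}^F\cap G_{\bx',0}^F}=|W(\phi,\phi')|.\]
\end{theorem}
\begin{proof}
The dual of $R_{B',A'}(\phi')$ is $R_{B',A'}({\phi'}\i)$. We apply Lemma \ref{trace} to $\BG=G_r\times G'_{r'}$, to $\nu=0$, and to a sufficiently deep truncation $\BJ$ of $G_{\bx,0}\cap G_{\bx',0}$. The map $(y,y')\mapsto y{y'}\i$ identifies $\BC[\BG^{F^m}]e_\nu$ with $\CM$. So by \eqref{Theta}, the inner product is $\ev\tr\Theta$, where
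\[\Theta:\e_B\CM\e'_{B'}\to\e_B\CM\e'_{B'},\qquad f\mapsto\e_B\e_AF(f)\e'_{A'}\e'_{B'}.\]
By Lemma \ref{absorb} and its adjoint, $\Theta$ preserves $\iota_B\CM\iota'_{B'}$. By the same lemma, a power of $\Theta$ has image in $\iota_B\CM\e'_{B'}$, and even in $\iota_B\CM\iota'_{B'}$ if $(B',A')$ is good. If $\bx=\bx'$, these two spaces coincide by Proposition \ref{basis} (2).

Hence $\tr\Theta$ may be computed on $\iota_B\CM\iota'_{B'}$. By \eqref{frob} and Proposition \ref{basis} (3), the matrix of $\Theta$ on this space has entries in $\BZ[Q^{\pm1}]$. At $Q=1$ it is the permutation matrix of $F$ on $\Omega$. So $\ev\tr\Theta=|\Omega^F|=|W(\phi,\phi')|$.
\end{proof}

Theorem \ref{main} contains the formulas of Theorem \ref{intro-inter}, Theorem \ref{intro-compare} (1) and Corollary \ref{intro-Mackey}. It also shows that, for fixed $(\bx,T,\phi)$, the difference of the representations attached to two good pairs, possibly at different levels, has norm zero. This gives the rest of Theorem \ref{intro-inter}, and Theorem \ref{intro-compare} (2).

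\begin{proof}[Proof of Corollary \ref{intro-sup}]
As $T$ is unramified and elliptic, it determines $G_{\bx,0}$, and $T(k)=Z(k)T(\CO_k)$. Suppose $g\in G(k)$ intertwines $\pm R^\circ(\phi')$ with $\pm R^\circ(\phi)$. Applying Theorem \ref{intro-inter} to the $g$-conjugate of the second datum, we find $n\in G_{\bx,0}^FgG_{\bx',0}^F$ with ${}^nT'=T$ and ${}^n\phi'=\phi$ on $T(\CO_k)$.

For $(T',\phi')=(T,\phi)$ this forces $g\in Z(k)G_{\bx,0}^F$, so $\pi(\phi)$ is irreducible and supercuspidal. If $\pi(\phi)\cong\pi(\phi')$, then some $g$ intertwines, by Mackey's decomposition. The central characters agree, so ${}^n\phi'=\phi$ on $T(k)$. The converse holds since $R^\circ(\phi)$ involves no choices.
\end{proof}

\section{A computation on a Springer fiber}\label{sec:springer}
In this section $m\ge1$ is arbitrary, and all groups and flags are over $\BF_Q$.

\subsection{The operators $\tau_i$}
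Let $X$ be the endomorphism of a vector space with basis $a_1,\dots,a_5,b_1,\dots,b_5$ given by $Xb_j=a_j$ and $Xa_j=0$. Let $\CB_X$ be the set of full flags $V=(V_i)$ with $XV_i\subseteq V_{i-1}$ for all $i$. The space $\BC[\CB_X]$ has the orthonormal basis $[V]$. For $1\le i\le9$ define self-adjoint operators as follows.
\begin{itemize}
\item $\tau_i[V]$ is the sum of the flags in $\CB_X$ which differ from $V$ exactly in the $i$-th subspace.
\item $P_i[V]=[V]$ if $XV_{i+1}\subseteq V_{i-1}$, and $P_i[V]=0$ otherwise.
\end{itemize}
The sum $\tau_i[V]$ has $Q$ terms if $P_i[V]\neq0$, and none otherwise. Hence $P_i=Q\i\tau_i(\tau_i-Q+1)$.

Consider noncommutative polynomials in the $\tau_i$ over $\BZ[Q^{\pm1}]$, with $Q$ regarded as an indeterminate. We say that such a polynomial has \emph{type} $w\in S_{10}$ if at $Q=1$ it is a combination of monomials $\tau_{i_1}\cdots\tau_{i_l}$ with $s_{i_1}\cdots s_{i_l}=w$. Here $s_i=(i,i+1)$. Types are multiplicative, and adjoints have inverse types. The polynomials $\tau_i$ and $\tau_i-Q+1$ have type $s_i$, while $P_i$ and $1-P_i$ have type $1$.

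The centralizer of $X$ is $Z_X=\GL_5(\BF_Q[X]/(X^2))$, and it commutes with the $\tau_i$. It contains the one-parameter subgroups $x_{ij}(c)=1+cE_{ij}$ (for $i\ne j$) and $y_{ij}(c)=1+cXE_{ij}$. Explicitly,
\[x_{ij}(c):\ a_j\mapsto a_j+ca_i,\ b_j\mapsto b_j+cb_i,\qquad y_{ij}(c):\ b_j\mapsto b_j+ca_i.\]
Let $N\subseteq Z_X$ be the group of elements $z_0+Xz_1$ with $z_0$ upper unitriangular. Define a homomorphism $\eta:N\to\BF_Q$ and a self-adjoint idempotent $e$ by
\[\eta(z_0+Xz_1)=\sum_{i=1}^4(z_0)_{i,i+1}+(z_1)_{51},\qquad e=|N|\i\sum_{n\in N}\psi_m(\eta(n))n.\]
Put $\CV=e\BC[\CB_X]$. For $z\in\GL_5(\BF_Q)$ we have
\begin{equation}\label{eta}
\eta(zy_{ij}(c)z\i)=c\,z_{5i}\,(z\i)_{j1}.
\end{equation}
We will repeatedly use the following observation.
\begin{itemize}
\item[$(*)$] If a one-parameter subgroup $h$ fixes $V$, if $zh(c)z\i\in N$ for all $c$, and if $\eta(zh(c)z\i)$ is a nonzero linear function of $c$, then $ez[V]=0$.
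\end{itemize}

An ordering $v$ of the ten basis vectors in which each $a_j$ precedes $b_j$ defines a flag $v\in\CB_X$. We put $\d_v=e[v]$. The subgroup $x_{ij}$ fixes $v$ if and only if $a_i$ precedes $a_j$ and $b_i$ precedes $b_j$. The subgroup $y_{ij}$ fixes $v$ if and only if $a_i$ precedes $b_j$. The stabilizer of $v$ in $N$ is defined by the vanishing of the other off-diagonal entries of $z_0$ and the other entries of $z_1$.

Call $v$ \emph{admissible} if none of $x_{12},x_{23},x_{34},x_{45},y_{51}$ fixes it. Then $\|\d_v\|^2\sim1$ if $v$ is admissible, and $\d_v=0$ otherwise. Writing $\mathbf j$ for the consecutive pair $a_j,b_j$, we have two admissible orderings
\[v_0=(a_4,\mathbf3,\mathbf2,\mathbf1,\mathbf5,b_4),\qquad v_1=(a_2,\mathbf1,\mathbf5,\mathbf4,\mathbf3,b_2).\]
Let $E$ be the orthogonal projection of $\CV$ onto $\BC\d_{v_0}$. The goal of this section is the following result.

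\begin{proposition}\label{all-types}
For every $w\in S_{10}$ there are a polynomial $D$ of type $w$ and $c\in\BZ[Q^{\pm1}]$ with $c(1)\ne0$, both independent of $q$ and $m$, such that $D$ acts on $\CV$ as $c(Q)E$.
\end{proposition}

\subsection{A projection of rank one}
Put $\Pi_0=(1-P_2)(1-P_4)(1-P_6)(1-P_8)$ and $\Pi=\Pi_0(\tau_7-Q+1)\Pi_0$. Then $\Pi$ is self-adjoint and has type $s_7$.

\begin{lemma}\label{projection}
The operator $\Pi$ acts on $\CV$ as $-QE$.
\end{lemma}
\begin{proof}
Suppose $\Pi_0[V]\ne0$. For $1\le j\le4$ choose $\beta_j\in V_{2j+1}\smallsetminus V_{2j}$. Then $X\beta_j\in V_{2j}\smallsetminus V_{2j-1}$. So $\ker X=\operatorname{im}X$ is spanned by $V_1$ and the $X\beta_j$. Hence there is $\beta\notin V_9$ with $X\beta\in V_1$, and $X\beta\ne0$ because $X$ has rank $5$. This shows $V\in Z_Xv_0$.

Positions $7$ and $8$ of $v_0$ are occupied by $b_1$ and $a_5$. Exchanging them gives a flag killed by $1-P_6$. So $\Pi[v_0]=\sum_{c\in\BF_Q}y_{51}(c)[v_0]-Q[v_0]$. Since $Z_X=N\cdot\GL_5(\BF_Q)$, it suffices to compute $\Pi ez[v_0]$ for $z\in\GL_5(\BF_Q)$. By \eqref{eta} it equals $-Qez[v_0]$ if $z_{55}(z\i)_{11}\ne0$, and it is zero otherwise. In particular $\Pi\d_{v_0}=-Q\d_{v_0}$.

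Assume $z_{55}(z\i)_{11}\ne0$ and $ez[v_0]\ne0$. For $i\le4$ the subgroup $y_{i1}$ fixes $v_0$, so $z_{5i}=0$ by $(*)$ and \eqref{eta}. For $i\le3$ the subgroup $x_{i5}$ fixes $v_0$, and $zx_{i5}(c)z\i$ is an element of $N$ on which $\eta$ takes the value $cz_{4i}/z_{55}$. So $z_{4i}=0$. Thus $z$ is block upper triangular of type $(3,1,1)$.

The diagonal matrices and $x_{21},x_{31},x_{32}$ fix $v_0$. By the Bruhat decomposition of $\GL_3$ we get $zv_0\in Nv$, where $v$ is obtained from $v_0$ by permuting $\mathbf1,\mathbf2,\mathbf3$. The only admissible such $v$ is $v_0$. So $\Pi\CV=\BC\d_{v_0}$, and the statement follows as $\Pi$ is self-adjoint.
\end{proof}

\subsection{Moving the basis vectors}
We write $v\rightsquigarrow v'$ if there is a polynomial $D$, independent of $q$ and $m$, such that $D\d_v\sim\d_{v'}$ and the type of $D$ sends the position of each basis vector in $v$ to its position in $v'$. This relation is transitive.

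Let $u$ be a basis vector, and suppose that the three displayed vectors below occupy the positions $i,i+1,i+2$. Then
\begin{align*}
\tau_{i+1}\tau_i[\dots,u,a_j,b_j,\dots]&=\sum_{c\in\BF_Q}[\dots,a_j,b_j+cu,u,\dots],\tag{R}\\
\tau_i\tau_{i+1}[\dots,a_j,b_j,u,\dots]&=\sum_{c\in\BF_Q}[\dots,u+ca_j,a_j,b_j,\dots].\tag{L}
\end{align*}
Indeed, among the $Q$ flags produced by the first operator, only the coordinate flag $(\dots,a_j,u,b_j,\dots)$ is not killed by the second one. In both formulas the right side is $\sum_ch(c)[v']$, where $v'$ is the new ordering. In (R) we have $h=y_{lj}$ if $u=a_l$, and $h=x_{lj}$ if $u=b_l$. In (L) we have $h=x_{jl}$ if $u=a_l$, and $h=y_{jl}$ if $u=b_l$.

\begin{lemma}\label{move}
We have $v_0\rightsquigarrow v_1$.
\end{lemma}
\begin{proof}
Step (1). Use (R) to move $b_2$ past $\mathbf1$ and $\mathbf5$. This turns $[v_0]$ into $\sum x_{21}(c)x_{25}(c')[v]$, where
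\[v=(a_4,\mathbf3,a_2,\mathbf1,\mathbf5,b_2,b_4).\]
The two factors commute, and $x_{25}\subseteq\ker\eta$. The subgroup $y_{52}$ fixes $v$, and $\eta(x_{21}(c)y_{52}(t)x_{21}(-c))=-ct$. By $(*)$, only the terms with $c=0$ survive after applying $e$. So $v_0\rightsquigarrow v$.

Step (2). Use (L) to move $a_2,a_1,b_1,a_5,b_5$ in turn past $\mathbf3$. The new ordering is
\[v'=(a_4,a_2,\mathbf1,\mathbf5,\mathbf3,b_2,b_4),\]
and the sum runs over the commuting subgroups $x_{32},x_{31},y_{31},x_{35},y_{35}$. The last three lie in $\ker\eta$. Let $z=x_{32}(c)x_{31}(c')$. The subgroups $y_{53}$ and $x_{13}$ fix $v'$. We have $\eta(zy_{53}(t)z\i)=-c't$. If $c'=0$, then $zx_{13}(t)z\i=1+tE_{13}-ctE_{12}$ lies in $N$, with $\eta=-ct$. By $(*)$ only $z=1$ survives, so $v\rightsquigarrow v'$.

Step (3). Put
\[v''=(a_2,a_4,\mathbf1,\mathbf5,\mathbf3,b_2,b_4),\qquad v'''=(a_2,a_4,\mathbf1,\mathbf5,\mathbf3,b_4,b_2).\]
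Then $\tau_1[v']=[v'']+\sum_{c\ne0}x_{24}(c)[v']$ and $\tau_9[v'']=\sum_cx_{24}(c)[v''']$. Since $x_{24}\subseteq\ker\eta$, we get $(\tau_1-Q+1)\d_{v'}=\d_{v''}$ and $\tau_9\d_{v''}=Q\d_{v'''}$.

Step (4). Use (R) to move $a_4$ past $\mathbf1$ and $\mathbf5$, and then (L) to move $b_4$ past $\mathbf3$. The subgroups which occur are $y_{41}$, $y_{45}$ and $y_{34}$, and they lie in $\ker\eta$. So $v'''\rightsquigarrow v_1$.
\end{proof}

\begin{lemma}\label{swap}
Let $v$ be admissible, with $a_{j+1},b_{j+1},a_j,b_j$ in the positions $i-1,\dots,i+2$. Then
\[D=(\tau_i-Q+1)P_i\tau_{i-1}\tau_{i+1}(\tau_i-Q+1)\]
has type $(i-1,i+1)(i,i+2)$, and $\<D\d_v,\d_v\>\sim-1$.
\end{lemma}
\begin{proof}
Let $v'$ and $v''$ be obtained from $v$ by reordering these four vectors as $a_{j+1},a_j,b_{j+1},b_j$ and as $a_j,a_{j+1},b_j,b_{j+1}$ respectively. Then $v'$ is admissible and $v''$ is not. We have
\begin{align*}
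\tau_i[v]&=[v']+\sum_{c\ne0}y_{j,j+1}(c)[v],\\
P_i\tau_{i-1}\tau_{i+1}[v']&=[v'']+\sum_{c\ne0}x_{j,j+1}(c)[v'].
\end{align*}
As $\eta(y_{j,j+1}(c))=0$ and $\eta(x_{j,j+1}(c))=c$, this gives $(\tau_i-Q+1)\d_v=\d_{v'}$ and $P_i\tau_{i-1}\tau_{i+1}\d_{v'}=-\d_{v'}$. So $\<D\d_v,\d_v\>=-\|\d_{v'}\|^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{all-types}]
Let $\Gamma$ be the set of $w$ for which the statement holds. It is closed under multiplication. By Lemma \ref{projection}, $E$ is given by the polynomial $Q^{-2}\Pi^2$, of type $1$. So if some $D$ of type $w$ satisfies $\<D\d_{v_0},\d_{v_0}\>\sim-1$, then $EDE$ shows that $w\in\Gamma$.

Identify $S_{10}$ with the group of permutations of the basis vectors by means of $v_0$. Lemma \ref{projection} gives $(b_1,a_5)\in\Gamma$. Lemma \ref{swap} for $v_0$ gives $(a_j,a_{j+1})(b_j,b_{j+1})\in\Gamma$ for $j=1,2$. For $j=3,4$ we obtain the same by considering $D_1^*DD_1$, where $D_1$ is given by Lemma \ref{move} and $D$ by Lemma \ref{swap} for $v_1$.

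Thus $\Gamma$ contains the diagonal subgroup $S_5$. It therefore contains all transpositions $(b_i,a_j)$ with $i\ne j$, and these generate $S_{10}$.
\end{proof}

\section{Failure of the Mackey formula}\label{sec:counter}
In this section we prove Theorem \ref{intro-counter}. We assume $p\in\varpi^2\CO_k$, so that $\CO_k/\varpi^2=\BF_q[\varpi]/(\varpi^2)$. We take $r=1$ and let $\bx$ be the standard hyperspecial point. Let $\sigma$ be the $q$-th power map on coordinates.

Fix a $10$-cycle, and let $D$ and $c$ be attached to it by Proposition \ref{all-types}. Let $d\ge1$ be an upper bound for the lengths of the monomials of $D$. For $w=(w_1,\dots,w_d)\in\{1,s_1,\dots,s_9\}^d$, let $\tau_w$ be the product of the corresponding $\tau_i$, omitting the entries equal to $1$.

\subsection{The group $\Res_{k_d/k}\GL_{10}$}
Let $G=\Res_{k_d/k}\GL_{10}$. Then $G_1=G_0\ltimes(1+\varpi\fg)$, where $G_0=\GL_{10}(\ov\BF_q)^d$, $\fg$ is its Lie algebra, and $F(g_1,\dots,g_d)=(\sigma g_2,\dots,\sigma g_d,\sigma g_1)$. Let $T^0\subseteq B^0$ be the standard maximal torus and Borel subgroup.

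We view $w$ as a tuple of permutation matrices. By Lang's theorem there is $a\in G(\CO_\brk)$ with $a\i F(a)=w$ whose image in $G_1$ lies in $G_0$. Put $T={}^aT^0$ and $B={}^aB^0$. If $w_1\cdots w_d$ is a $10$-cycle, then $T\cong\Res_{k_{10d}/k}\BG_m$ is elliptic.

We regard $N$ and $\eta$ as defined over $\BF_q$, and identify $X$ with $(X,\dots,X)\in\fg^F$. Put
\[\BJ=N^d\ltimes(1+\varpi\fg),\qquad\nu(n(1+\varpi Y))=\sum_{j=1}^d\eta(n_j)+\tr(XY).\]

\begin{lemma}\label{mult}
We have $\<R_B(1),\psi\circ\nu\>_{\BJ^F}=\ev\tr(\tau_w\sigma^d;\CV)$.
\end{lemma}
\begin{proof}
We use Lemma \ref{trace} and \eqref{Theta}, apply $g\mapsto g\i$, and then multiply on the right by $a$. The space in \eqref{Theta} becomes the $d$-th tensor power of $ee_X\BC[\CB_1]$. Here $\CB_1$ is the set of full flags over $\BF_Q[\varpi]/(\varpi^2)$, and $e_X$ is the average of $\psi_m(\tr XY)(1+\varpi Y)$ over $Y\in\mathfrak{gl}_{10}(\BF_Q)$. Up to $\sim$, the operator becomes $F$ followed by the Hecke operator of $w_j$ on the $j$-th factor.

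Every element of $\CB_1$ is conjugate under $1+\varpi\mathfrak{gl}_{10}$ to a unique constant flag $V$. We have $e_X[V]\ne0$ if and only if $X$ is orthogonal to the Borel subalgebra $\mathfrak b_V$, that is, $V\in\CB_X$. So $e_X\BC[\CB_1]\cong\BC[\CB_X]$.

The Hecke operator of $s_i$ sends $[V]$ to a sum of $Q^2$ flags. They form the orbits under $1+\varpi\mathfrak b_V$ of the $Q$ constant flags $V'$ which differ from $V$ exactly in the $i$-th subspace. Each orbit has $Q$ elements. So this operator acts on $\BC[\CB_X]$ as $Q\tau_i$. Finally, $F$ is $\sigma$ on each factor followed by a cyclic shift, and $\sigma$ commutes with the $\tau_i$. Hence the trace on $\CV^{\otimes d}$ is $\sim\tr(\tau_w\sigma^d;\CV)$.
\end{proof}

Write $D=\sum_wc_w(Q)\tau_w$, so that $c_w(1)=0$ unless $w_1\cdots w_d$ is the chosen $10$-cycle. The operator $\sigma$ on $\CV$ is unitary and fixes $\d_{v_0}$. So $\tr(D\sigma^d;\CV)=c(Q)$, and
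\[\sum_wc_w(1)\ev\tr(\tau_w\sigma^d;\CV)=c(1)\ne0.\]
By Lemma \ref{mult}, there is a $w$ for which $T$ is elliptic and
\begin{equation}\label{nonzero}
\<R_B(1),\psi\circ\nu\>_{\BJ^F}\ne0.
\end{equation}
We fix such a $w$. On the other hand, $R^\circ(1)$ is inflated from $G_0^F$ by Theorem \ref{intro-inter}, and $\psi\circ\nu$ is nontrivial on $(1+\varpi\fg)^F$. So
\begin{equation}\label{zero}
\<R^\circ(1),\psi\circ\nu\>_{\BJ^F}=0.
\end{equation}

The restriction of $R_{B,A}(\phi)$ to a $p$-subgroup of $G_1^F$ does not depend on $\phi|_{T_0^F}$. This follows from the fixed point formula \cite[Theorem 3.2]{DL76}, as $T_0^F$ has order prime to $p$ and acts freely on the variety. So \eqref{nonzero} and \eqref{zero} hold with $1$ replaced by any $\phi$ of depth zero. Take $\phi$ to be faithful on $T_0^F=\BF_{q^{10d}}^\times$. Then $|W(\phi,\phi)|=1$, and $R_B(\phi)\ne R^\circ(\phi)$ is not inflated from $G_0^F$. By Theorem \ref{intro-compare} (1), this proves Theorem \ref{intro-counter} for $G$.

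\subsection{The group $\GL_{10d}$}
Embed $G$ in $\tilde G=\GL_{10d}$ in the standard way, and mark the objects attached to $\tilde G$ with a tilde. Choose $\zeta$ with $\BF_{q^d}=\BF_q(\zeta)$. We view it as a central element of $\fg^F$, so that its centralizer in $\tilde G_0$ is $G_0$. Put $\xi=\zeta+X$ and $\tilde\BJ=N^d\ltimes(1+\varpi\tilde\fg)$, and define $\tilde\nu$ like $\nu$, with $\xi$ in place of $X$. Let $\phi$ be the character of $T_1^F$ which is trivial on $T_0^F$ and sends $1+\varpi Y$ to $\psi(\tr\zeta Y)$.

\begin{lemma}\label{levi}
Let $\tilde C,\tilde A\supseteq T$ be Borel subgroups of $\tilde G$, with intersections $C,A$ with $G$. Then
\[\<R_{\tilde C,\tilde A}(\phi),\psi\circ\tilde\nu\>_{\tilde\BJ^F}=\<R_{C,A}(1),\psi\circ\nu\>_{\BJ^F}.\]
\end{lemma}
\begin{proof}
We work with $\BF_Q$-points. Let $\tilde e_\xi$ and $e_\xi$ be the idempotents of $1+\varpi\tilde\fg$ and $1+\varpi\fg$ for the character $\psi_m(\tr\xi Y)$. Let $\tilde{\mathfrak u}$ be the nilradical of the Lie algebra of $\tilde C_0$. For $g\in\tilde G_0$, the element $\e_{\tilde C}g\tilde e_\xi$ is nonzero if and only if ${}^g\xi\in\zeta+\tilde{\mathfrak u}$. The cosets $\tilde C_0g$ of such $g$ index a basis of $\e_{\tilde C}\BC[\tilde G_1]\tilde e_\xi$.

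For such $g$, the semisimple part ${}^g\zeta$ of ${}^g\xi$ lies in $\zeta+\tilde{\mathfrak u}$, and so is $\tilde C_0$-conjugate to $\zeta$. Hence $\tilde C_0g$ meets $G_0$, in a single $C_0$-coset. It follows that
\[\lambda_{\tilde C}:\e_C\BC[G_1]e_\xi\to\e_{\tilde C}\BC[\tilde G_1]\tilde e_\xi,\qquad f\mapsto\e_{\tilde C}f\tilde e_\xi\]
is bijective. These maps are compatible with $F$ and with the right action of $N^d$.

We claim that $\e_{\tilde A}\lambda_{\tilde C}(f)\sim\lambda_{\tilde A}(\e_Af)$ for all $\tilde A$ and $\tilde C$. By \eqref{between} we may assume that they are adjacent, with $\Phi_{\tilde C}\smallsetminus\Phi_{\tilde A}=\{\a\}$. Then $\e_{\tilde A}\e_{\tilde C}=\e_{\tilde A}e_{(U_\a)_1}$. If $\a$ is a root of $G$, then $e_{(U_\a)_1}f=f$ and the claim is clear.

Otherwise $A=C$. Let $u\in(U_\a)_1$ and $g\in G_0$. If $u$ has nontrivial image in $\tilde G_0$, then $\e_{\tilde A}ug\tilde e_\xi=0$. Indeed, $\a(\zeta)\ne0$, so ${}^u\zeta$ has a nonzero component along $\a\notin\Phi_{\tilde A}$. If $u$ has trivial image, then $ug\tilde e_\xi=g\tilde e_\xi$, as the root space of $\a$ is orthogonal to ${}^g\xi\in\fg$. So the claim holds with the factor $Q\i$.

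Thus the traces \eqref{Theta} for $\tilde G$ and for $G$, both formed with $\phi$ and $\xi$, agree up to $\sim$. The character $g(1+\varpi Y)\mapsto\psi_m(\tr\zeta Y)$ of $G_1$, where $g\in G_0$, is $F$-invariant and trivial on the root subgroups. Twisting by it replaces $\phi$ by $1$ and $\xi$ by $X$. The statement now follows from Lemma \ref{trace}.
\end{proof}

Choose a Borel subgroup $\tilde B\supseteq T$ of $\tilde G$ with $\tilde B\cap G=B$. By Lemma \ref{levi}, \eqref{nonzero} and \eqref{zero}, the character $\psi\circ\tilde\nu$ has nonzero multiplicity in $R_{\tilde B}(\phi)$ and zero multiplicity in $R^\circ_{\tilde B}(\phi)$. As before, this remains true after multiplying $\phi$ by a faithful character of $T_0^F$. The resulting character has depth $1$ and trivial stabilizer, and $T$ is elliptic in $\tilde G$. By Theorem \ref{intro-compare} (1), the proof of Theorem \ref{intro-counter} is complete.

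\begin{thebibliography}{LNY26b}

\bibitem[Chan24]{Chan24} C. Chan, \emph{The scalar product formula for parahoric Deligne-Lusztig induction}, arXiv:2405.00671.

\bibitem[CI21]{CI21} C. Chan and A. B. Ivanov, \emph{Cohomological representations of parahoric subgroups}, Represent. Theory 25 (2021).

\bibitem[CMO19]{CMO19} T. Crisp, E. Meir and U. Onn, \emph{A variant of Harish-Chandra functors}, arXiv:1607.04486.

\bibitem[CMO21]{CMO21} T. Crisp, E. Meir and U. Onn, \emph{Principal series for general linear groups over finite commutative rings}, arXiv:1704.05575.

\bibitem[Dat09]{Dat09} J.-F. Dat, \emph{Finitude pour les repr\'esentations lisses de groupes $p$-adiques}, J. Inst. Math. Jussieu 8 (2009).

\bibitem[DL76]{DL76} P. Deligne and G. Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).

\bibitem[DM85]{DM85} F. Digne and J. Michel, \emph{Fonctions $L$ des vari\'et\'es de Deligne-Lusztig et descente de Shintani}, M\'em. Soc. Math. France 20 (1985).

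\bibitem[DI24]{DI24} O. Dudas and A. B. Ivanov, \emph{Orthogonality relations for deep level Deligne-Lusztig schemes of Coxeter type}, arXiv:2010.15489.

\bibitem[HR08]{HR} T. Haines and M. Rapoport, \emph{On parahoric subgroups}, Adv. Math. 219 (2008).

\bibitem[HN12]{HN12} X. He and S. Nie, \emph{Minimal length elements of finite Coxeter groups}, Duke Math. J. 161 (2012).

\bibitem[IN25]{IN25} A. B. Ivanov and S. Nie, \emph{Convex elements and cohomology of deep level Deligne-Lusztig varieties}, arXiv:2503.13412.

\bibitem[Kal19]{Kal} T. Kaletha, \emph{Regular supercuspidal representations}, J. Amer. Math. Soc. 32 (2019).

\bibitem[Kos61]{Kos} B. Kostant, \emph{Lie algebra cohomology and the generalized Borel-Weil theorem}, Ann. of Math. 74 (1961).

\bibitem[LNY26a]{LNY26a} B. Liu, S. Nie and Z. Yu, \emph{A geometric construction of supercuspidal representations}, arXiv:2610.34326.

\bibitem[LNY26b]{LNY26b} B. Liu, S. Nie and Z. Yu, \emph{Deep level Deligne-Lusztig representations of convex type}, arXiv:2611.39676.

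\bibitem[Lu79]{Lu79} G. Lusztig, \emph{Some remarks on the supercuspidal representations of $p$-adic semisimple groups}, Proc. Sympos. Pure Math. 33, Part 1 (1979).

\bibitem[Lu04]{Lu04} G. Lusztig, \emph{Representations of reductive groups over finite rings}, Represent. Theory 8 (2004).

\bibitem[Mal21]{Mal21} W. Malten, \emph{From braids to transverse slices in reductive groups}, arXiv:2111.01313.

\bibitem[NTY25]{NTY25} S. Nie, P. Tan and Q. Yu, \emph{Convex elements and Steinberg's cross-sections}, arXiv:2410.18865.

\bibitem[Roc98]{Roc98} A. Roche, \emph{Types and Hecke algebras for principal series representations of split reductive $p$-adic groups}, Ann. Sci. \'Ecole Norm. Sup. 31 (1998).

\bibitem[Sta09]{Sta09} A. Stasinski, \emph{Unramified representations of reductive groups over finite rings}, Represent. Theory 13 (2009).

\end{thebibliography}

\end{document}
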